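\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\gP}{\mathfrak{P}}
\newcommand{\hh}{\hat{h}_f}
\DeclareMathOperator{\ord}{ord}
\begin{document}
\title{On the distribution of Galois groups of iterates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Call a polynomial of degree $n$ full if, for every $k$, its $k$-th iterate
has the $k$-fold wreath power of $S_n$ as Galois group. Using the recently
announced proof of Vojta's height inequality, we show that for $n\ge3$ the
number of monic integer polynomials of degree $n$ and height at most $H$
that are not full has exact order $H^{n-1}$. Thus van der Waerden's
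conjecture holds for all iterates at once, and almost all polynomials have
a surjective arboreal Galois representation. The main step is an open image
theorem that is uniform in the polynomial.
\end{abstract}
\maketitle

\section{Introduction}
A randomly chosen polynomial ought to have the largest Galois group that its
shape permits. Fix $n\ge2$, and let $E_n(H)$ be the number of polynomials
\begin{equation}\label{poly}
  f(X)=X^n+a_1X^{n-1}+\ldots+a_n
\end{equation}
with integer coefficients $|a_i|\le H$ whose Galois group is not $S_n$.
Van der Waerden \cite{W} proved that $E_n(H)=o(H^n)$, and Gallagher \cite{G}
obtained the bound $O(H^{n-1/2}\log H)$. Dietmann \cite{D} went further for
subgroups of large index by counting points on resolvent curves. Bhargava
\cite{B} then established van der Waerden's conjecture
\begin{equation}\label{bhargava}
  E_n(H)\ll_n H^{n-1}\qquad(n\ge3),
\end{equation}
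which is sharp because of the polynomials with $a_n=0$. Very recently
Ben-Porath \cite{BP} has shown that for $n\ge6$ only
$O(H^{\lceil n/2\rceil+1})$ of the exceptions are irreducible.

These results concern the first stage of an infinite tower. Write $f^k$ for
the $k$-th iterate of $f$. If $f^k$ is separable, then its roots are the
leaves of an $n$-ary tree with root $0$, in which $x$ is joined to $f(x)$.
So the Galois group $G_k(f)$ of $f^k$ lies in the automorphism group
$W_k=S_n\wr\cdots\wr S_n$ of this tree. We call $f$ \emph{full} if $f^k$ is
separable and $G_k(f)=W_k$ for every $k$. In other words, the arboreal Galois
representation of $f$ is surjective.

Odoni \cite{O} showed that the generic polynomial is full, and conjectured
that full polynomials of every degree exist over every Hilbertian field of
characteristic zero. Over $\Q$, special examples were constructed by Stoll
\cite{St}, Looper \cite{L}, Benedetto and Juul \cite{BJ}, Kadets \cite{K}
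and Specter \cite{Sp}, and these cover all degrees. The typical polynomial is
harder to reach. Hilbert's irreducibility theorem controls only finitely many
$k$ at a time, and over some Hilbertian fields the conjecture is false
\cite{DK}. We know of no earlier result, conditional or not, showing for some
$n\ge3$ that a positive proportion of polynomials are full. Let
\[
  E_n^\infty(H)=\#\{(a_1,\ldots,a_n)\in\Z^n:
  |a_i|\le H\ (1\le i\le n)\text{ and $f$ is not full}\}.
\]

Our results rest on Vojta's height inequality, stated as Lemma \ref{vojta}
below. It was conjectured in \cite{V}, and a proof was released in December
2026 \cite{OAI}. We use it as a black box and have not checked that proof.
It is the only unrefereed input to our arguments, so the results may also be
read as consequences of Vojta's conjecture.

\begin{theorem}\label{count}
For $H\ge2$ we have
\[
  E_n^\infty(H)\asymp_n H^{n-1}\quad(n\ge3),\qquad
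  E_2^\infty(H)\asymp H\log H.
\]
\end{theorem}

So imposing infinitely many conditions in place of one changes the number of
exceptions only by a bounded factor. Odoni's interest in the question came
from prime divisors of recurrence sequences, and here we obtain the following.

\begin{corollary}
Let $n\ge3$. All but $O_n(H^{n-1})$ integer polynomials \eqref{poly} with
$|a_i|\le H$ have the following property: for every $t\in\Z$, the primes
dividing at least one of $f(t),f^2(t),f^3(t),\ldots$ have density zero.
\end{corollary}

Indeed, if $f$ is full then no term vanishes, so $f^k$ has a root modulo all
but finitely many of these primes. By Chebotarev's theorem their upper density
is at most the proportion of elements of $W_k$ fixing a leaf, and this tends
to zero with $k$ by \cite{O}.

Theorem \ref{count} comes from a statement about individual polynomials. Let
$h$ be the absolute logarithmic height, and put
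\[
  \tau(f)=1+h(1:a_1:\ldots:a_n),\qquad
  \hh(z)=\lim_{k\to\infty}n^{-k}h(f^k(z)).
\]
Let $\gamma_1,\ldots,\gamma_{n-1}$ be the critical points of $f$, that is,
the roots of $f'$ listed with multiplicity. Their mean is $x_0=-a_1/n$. We say
that $f$ is \emph{$m$-free} if $f(x_0)\ne x_0$ and the numbers
\[
  f^j(\gamma_i)\qquad(1\le i\le n-1,\ 0\le j\le m)
\]
are pairwise distinct. We say that $f$ is \emph{free} if it is $m$-free for
all $m$.

\begin{theorem}\label{open}
Let $n\ge2$, let $K$ be a number field and let $\eta>0$. There is a positive
integer $m=m(n,K,\eta)$ with the following property. Suppose that $f\in K[X]$
is monic of degree $n$ and $m$-free, that $f^m$ is irreducible over $K$, and
that
\begin{equation}\label{crit}
  \hh(\gamma)\ge\eta\,\tau(f)
\end{equation}
for some critical point $\gamma$. Then for every $k>m$ the polynomial $f^k$ is
separable, and its Galois group $G_k(f)$ over $K$ contains the kernel of
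$W_k\to W_{k-1}$. In particular, if $G_m(f)=W_m$ then $f$ is full.
\end{theorem}

Condition \eqref{crit} is mild. By Ingram \cite{I}, for suitable $\eta$ it
holds for all but finitely many $f\in K[X]$ with $a_1=0$. The closest earlier
results are also based on Vojta's conjecture. Hindes \cite{Hi} obtained a
uniform level $m$ in one-parameter families of quadratic polynomials. Bridy and
Tucker \cite{BT} proved a finite index theorem for a fixed cubic, assuming in
addition that its iterates have a bounded number of irreducible factors.

As in those papers, we use primes dividing $f^k(\gamma)$ exactly once, whose
inertia groups are generated by transpositions. The use of the $abc$ inequality
to find such primes follows Gratton, Nguyen and Tucker \cite{GNT}, and the
treatment of common divisors by blowing up follows Silverman \cite{Si} and
Huang \cite{Hu}. We have to make both uniform in $f$. The main difficulty,
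however, is that one transposition is not enough: for a root $\beta$ of
$f^{k-1}$, the polynomial $f(X)-\beta$ might be reducible over $K(\beta)$. The
degree of this field is unbounded, so Vojta's inequality does not apply to it.
Our remedy is Lemma \ref{share}, which shows unconditionally that no pair of
roots accounts for much more than its fair share of the height of
$f^k(\gamma)$. Since our primes exhaust nearly all of that height, every pair
must receive one of them. The method does not make $m$ effective, and we do not
obtain an asymptotic formula for $E_n^\infty(H)$.

\section{Preparations}
Throughout, $K$ is a fixed number field, and the polynomials that we iterate
are monic of degree $n$. We recall (see \cite{CS}) that
\begin{equation}\label{heights}
  \hh(f(z))=n\hh(z),\qquad \hh(z)=h(z)+O_n(\tau(f)).
\end{equation}
Hence the roots of all iterates have height $O(\tau(f))$, and
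$h(f^j(\gamma))\ll n^j\tau(f)$ for each critical point $\gamma$. If a number
field of bounded degree is generated by elements of height $O(\tau)$, where
$\tau\ge1$, then the logarithm of its absolute discriminant is $O(\tau)$.

The \emph{weight} of a prime $\p$ of a number field $L$ is
$\ell(\p)=(\log N\p)/[L:\Q]$, and the weight of a set of primes is the sum of
their weights. We say that $\p$ divides $z\in L^*$ if $\ord_\p z>0$. Let
$\rho(z)$ be the weight of the primes dividing $z$, and $\rho(z,z')$ that of
the primes dividing both $z$ and $z'$. Then
\begin{equation}\label{zeros}
  \rho(z)\le\sum_\p\max(0,\ord_\p z)\,\ell(\p)\le h(z).
\end{equation}

Distinct roots $x,y$ of $f^k$ are \emph{siblings} if $f(x)=f(y)$. Such a pair
is a zero of
\[
  \Gamma_f(X,Y)=\frac{f(X)-f(Y)}{X-Y},
\]
which is monic of degree $n-1$ in each variable. The transpositions in $W_k$
are exactly the transpositions of siblings. They form one conjugacy class, and
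they generate the kernel of $W_k\to W_{k-1}$.

\begin{lemma}\label{vojta}
Let $Y$ be a smooth projective variety over a number field $K_0$, with
canonical divisor $K_Y$. Let $D$ be a normal crossings divisor and $A$ a big
divisor on $Y$, and let $r\ge1$ and $\epsilon>0$. Then all algebraic points $P$
with $[K_0(P):K_0]\le r$ outside some proper closed subset of $Y$ satisfy
\[
  h_{K_Y+D}(P)\le N^{(1)}(D,P)+d(P)+\epsilon h_A(P)+O(1).
\]
Here $N^{(1)}(D,P)$ is the weight of the primes of $K_0(P)$ modulo which $P$
lies on $D$ in a fixed model, and $d(P)$ is the logarithm of the root
discriminant of $K_0(P)$.
\end{lemma}
\begin{proof}
This is Conjecture 2.3 of \cite{V}; see Theorem A of \cite{OAI}.
\end{proof}

\begin{lemma}\label{mordell}
The number of rational points on a smooth projective geometrically irreducible
curve of genus $g\ge2$ over $\Q$ is bounded in terms of $g$.
\end{lemma}
\begin{proof}
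By Lemma \ref{vojta} with $D=0$ and $A=K_Y$, the rational points on a variety
of general type over a number field are not Zariski dense. Now apply Theorem
1.1 of \cite{CHM}.
\end{proof}

For the next lemma, let $V$ be an irreducible affine variety over
$\overline{\Q}$, possibly a point, with function field $\FF$. Let $b$ run
through a sequence of points of $V(\overline{\Q})$ of bounded degree which is
\emph{generic}, meaning that each proper closed subset contains only finitely
many terms. Put $L=K(b)$ and $\tau=1+h(b)$. A polynomial over $\FF$ is always
specialized at $b$ before it is evaluated.

\begin{lemma}\label{family}
Each of the following holds for all but finitely many terms $b$ and all
$w,w'\in L$, with implied constants independent of $b,w,w'$.
\begin{itemize}
\item[(a)] Let $Q\in\FF[X]$ be monic and separable of degree $N\ge3$. If
$Q(w)\ne0$, then $\rho(Q(w))\ge(N-3)h(w)-O(\tau)$.
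\item[(b)] Let $R\in\FF[X,Y]$ define a curve all of whose components over
$\overline{\FF}$ have geometric genus at least $2$. If $R(w,w')=0$, then
$h(w)\ll\tau$.
\item[(c)] Let $Q_1,Q_2\in\FF[X]$ be monic and separable. There is a nonzero
$R\in\FF[X,Y]$, independent of $b$, such that $R(w,w')\ne0$ implies
\[
  \rho(Q_1(w),Q_2(w'))\le3h(w)+3h(w')+O(\tau).
\]
\end{itemize}
\end{lemma}
\begin{proof}
In (a) let $Y=\PP^1_\FF$, and let $D$ be the divisor of zeros of $Q$. In (b) we
may assume that $R$ is irreducible over $\FF$, and we let $Y$ be the
normalization of the closure of the curve in $\PP^1\times\PP^1$. In (c) let $Y$
be the blow-up of $\PP^1\times\PP^1$ along the reduced finite scheme
$\{Q_1=0\}\times\{Q_2=0\}$, with exceptional divisor $E$. In the last two cases
put $D=0$. Let $A$ be the pull-back of $\mathcal{O}(1)$ or $\mathcal{O}(1,1)$.

By resolution of singularities, $Y$ is the generic fibre of a morphism from a
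smooth projective variety $\mathcal{Y}$ to the projective closure
$\overline{V}$, such that the maps to $\PP^1$ extend to $\mathcal{Y}$ and the
closure of $D$ is smooth. All this is defined over a number field
$K_0\supseteq K$. The sum of $A$ and the pull-back of a hyperplane section of
$\overline{V}$ is big. Outside a proper closed subset, $(b,w)$ or $(b,w,w')$
gives a point $P\in\mathcal{Y}(K_0L)$.

The logarithmic discriminant of $K_0L$ is $O(\tau)$. Hence $d(P)\ll\tau$, and
the weights below change by $O(\tau)$ if they are computed in $L$ rather than
in $K_0(P)$, because only ramified primes are affected. A prime divisor of
$\mathcal{Y}$ that does not dominate $\overline{V}$ lies in the pull-back of a
hypersurface section of $\overline{V}$. Its height and its counting function at
$P$ are therefore $O(\tau)$ for all but finitely many $b$. So up to $O(\tau)$
only the generic fibre matters, and Lemma \ref{vojta} on $\mathcal{Y}$ gives
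\begin{equation}\label{relative}
  h_{K_Y+D}(P)\le N^{(1)}(D,P)+\epsilon h_A(P)+O(\tau),
\end{equation}
unless our point lies on the specialization of a fixed proper closed subset of
$Y$. In (c) we choose $R$ to vanish on the image of this subset and to be
divisible by $Q_1(X)Q_2(Y)$. In (a) and (b) the subset is finite. On it $w$ is
a root of a fixed nonzero polynomial over $\FF$, so $h(w)\ll\tau$ and there is
nothing to prove.

In (a) the divisor $K_Y+D$ has degree $N-2$, and
$N^{(1)}(D,P)\le\rho(Q(w))+O(\tau)$ since $Q$ is monic. So we take $\epsilon=1$
in \eqref{relative}. In (b) the divisor $K_Y$ is ample, so
$h_A(P)\le e\,h_{K_Y}(P)+O(\tau)$ for some constant $e$, and we take
$\epsilon=1/(2e)$. In (c) we have $K_Y=E-2A$ and
$\rho(Q_1(w),Q_2(w'))\le h_E(P)+O(\tau)$, and we take $\epsilon=1$.
\end{proof}

The remaining lemmas do not depend on Lemma \ref{vojta}. In them, $\Omega$ is
an algebraically closed field of characteristic zero.

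\begin{lemma}\label{exists}
For each $m$, the polynomials \eqref{poly} that are not $m$-free lie in a
hypersurface of $\A^n$ defined over $\Q$.
\end{lemma}
\begin{proof}
Being $m$-free amounts to the non-vanishing of a polynomial expression that is
symmetric in the $\gamma_i$, and hence is a polynomial in $a_1,\ldots,a_n$. So
one example suffices. Take $F=X^n-nX+c$ with $c$ transcendental. Then
$F(x_0)\ne x_0$, the critical points are the $(n-1)$-th roots of unity $\zeta$,
and the values $F(\zeta)=c+(1-n)\zeta$ are distinct. For $j\ge1$, the polynomial
$F^j(\zeta)$ is monic of degree $n^{j-1}$ in $c$. This separates different $j$.
It also shows that $\Gamma_F(F^j(\zeta),F^j(\zeta'))$ has leading coefficient
$n$, so that $F^j(\zeta)\ne F^j(\zeta')$ implies
$F^{j+1}(\zeta)\ne F^{j+1}(\zeta')$.
\end{proof}

\begin{lemma}\label{mono}
Let $k\ge1$, and let $F\in\Omega[X]$ be $k$-free. Then $F^k(X)-t$ has Galois
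group $W_k$ over $\Omega(t)$, and $\Gamma_F$ is irreducible. If $F^k(x)=t$, then
the only fields between $\Omega(t)$ and $\Omega(x)$ are the $\Omega(F^j(x))$
with $0\le j\le k$.
\end{lemma}
\begin{proof}
This is well known (compare \cite{O} and \cite{JKMT}). Let $\gamma$ be a
critical point. Above $F^k(\gamma)$ the map $F^k$ ramifies only at $\gamma$,
with index $2$, so the inertia group there is generated by a transposition. For
$k=1$ the group is transitive and generated by transpositions, so it is $S_n$.
Double transitivity makes $\Gamma_F$ irreducible. For $k>1$ the group permutes
the sets of siblings transitively, and by the case $k=1$ the stabilizer of such
a set induces $S_n$ on it. So it contains all transpositions of $W_k$, and
equals $W_k$ by induction. Finally, intermediate fields correspond to blocks
containing $x$, and a block of $W_k$ containing two leaves contains all leaves
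descending from their nearest common ancestor.
\end{proof}

\begin{lemma}\label{disc}
Put $\Delta_j=\prod_i f^j(\gamma_i)\in\Q[a_1,\ldots,a_n]$. Then the discriminant
of $f^k$ is a nonzero constant times $\prod_{j=1}^k\Delta_j^{n^{k-j}}$, the
product $\Delta_1\cdots\Delta_k$ is squarefree, and $\deg\Delta_k\ge n^k$.
Moreover, $f^k$ has Galois group $W_k$ over $\C(a_1,\ldots,a_n)$.
\end{lemma}
\begin{proof}
The discriminant of a monic polynomial is a constant times the product of its
critical values, so the first claim follows from the chain rule. Put
$f_\mu(X)=f(X+\mu)-\mu$. Then
\begin{equation}\label{translate}
  f_\mu^k(X)=f^k(X+\mu)-\mu,\qquad
  \Delta_j(f_\mu)=\prod_i(f^j(\gamma_i)-\mu).
\end{equation}
If $f$ is free, Lemma \ref{mono} shows that the Galois group is already $W_k$
along the curve $\mu\mapsto f_\mu$. This gives the last claim.

Suppose that $P^2$ divides $\Delta_1\cdots\Delta_k$, with $P$ non-constant. The
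generic $f$ is free by Lemma \ref{exists}, so
$(\Delta_1\cdots\Delta_k)(f_\mu)$ is squarefree in $\mu$. Hence $P(f_\mu)=P(f)$
identically. Choosing $f$ with $P(f)=0$, we find that
$(\Delta_1\cdots\Delta_k)(f_\mu)$ vanishes for all $\mu$, contrary to
\eqref{translate}.

For the degree, consider the line $f=X^n+tX^{n-1}+t$. The value of $f^k$ at the
critical point $-(n-1)t/n$ has degree $n^k$ in $t$. Any other critical point is
$0$, and $f^k(0)\ne0$.
\end{proof}

Given $F$, we call an irreducible curve in $\A^2$ \emph{special} if it is a
horizontal or vertical line, or is one of the graphs $Y=F^e(X)$ and $X=F^e(Y)$
with $e\ge0$. The next lemma is in the spirit of Pakovich's work \cite{P} on the
curves $F^j(X)=U(Y)$.

\begin{lemma}\label{genus}
Let $n\ge3$, let $F\in\Omega[X]$ be free, and let $C$ be an irreducible curve
that is not special. Then for all large $J$, every component of the inverse
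image of $C$ under $(F^J,F^J)$ has geometric genus at least $2$.
\end{lemma}
\begin{proof}
Suppose not. Each component of genus at most $1$ at one level maps onto such a
component at the previous level. By K\"onig's lemma we obtain function fields
$E_j=\Omega(u_j,v_j)$, $j\ge0$, of genus at most $1$, with $u_j=F(u_{j+1})$ and
$v_j=F(v_{j+1})$. Here $u_0,v_0$ are the coordinates on $C$, and both are
non-constant.

Fix $i$. For $j\ge i$ the degree $[E_i(u_j):\Omega(u_j)]$ is non-increasing, so
it is eventually a constant $e$. Assume that $e\ge2$, and for large $j$ let
$B_j\subset\Omega$ be the set of finite branch points of this extension. The
Riemann--Hurwitz formula gives $1\le|B_j|\le2e$. Since the degree does not drop,
the cover at level $j+1$ is the whole pull-back under $F$ of the cover at level
$j$. So $B_{j+1}$ contains all non-critical points of $F^{-1}(B_j)$. A critical
value has $n-2\ge1$ non-critical preimages, and any other point has $n$. Thus
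$|B_{j+1}|\ge|B_j|$, and the inequality is strict unless $B_j$ consists of
critical values. For large $j$, therefore, both $B_j$ and $B_{j+1}$ consist of
critical values. Then $F$ maps one critical value to another, which contradicts
freeness.

Hence $E_i\subseteq\Omega(u_j)$ for all large $j$, and likewise
$E_i\subseteq\Omega(v_j)$. So for large $j$ there is a $j'$ with
$\Omega(v_0)\subseteq\Omega(u_j)\subseteq\Omega(v_{j'})$. By Lemma \ref{mono} we
have $\Omega(u_j)=\Omega(v_{j+c})$ for some $c\in\Z$, and comparing degrees
shows that $c$ is independent of $j$. Write $u_j=\sigma_j(v_{j+c})$ with a
M\"obius map $\sigma_j$. Then
\[
  \sigma_j\circ F=F\circ\sigma_{j+1}.
\]
As $\infty$ is the only point of ramification index $n$, the map $\sigma_{j+1}$
is affine and permutes the critical points. So it fixes their mean $x_0$, and
consequently $\sigma_j$ fixes $F(x_0)$. For large $j$, then, $\sigma_j$ fixes
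the three distinct points $\infty$, $x_0$ and $F(x_0)$. Hence $u_j=v_{j+c}$, and
$C$ is one of the special graphs. This is a contradiction.
\end{proof}

We now bound the extent to which two siblings can be congruent to a critical
point. The basis of products of iterates used in the proof is borrowed from
Baker and Rumely \cite{BR}.

\begin{lemma}\label{share}
Let $\epsilon>0$, and let $k$ be sufficiently large in terms of $n$, $K$ and
$\epsilon$. Let $f\in K[X]$ be $1$-free, with $f^{k-1}$ irreducible over $K$.
Let $\gamma$ be a critical point, put $\lambda=f''(\gamma)/2$, and let $x,y$ be
sibling roots of $f^k$. In any number field containing $K(\gamma,x,y)$, put
\[
  \kappa(x,y)=\sum_{\gP}\ord_{\gP}(x-\gamma)\,\ell(\gP),
\]
summed over the primes $\gP$ at which $a_1,\ldots,a_n,\gamma,\lambda^{-1}$ are
integral and $x\equiv y\equiv\gamma$. Then
\[
  \kappa(x,y)\le\frac{\hh(\gamma)}{n-1}+\epsilon\,\tau(f).
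\]
\end{lemma}
\begin{proof}
Write $\tau=\tau(f)$. Implied constants depend only on $n$ and $K$. The
polynomial $\Gamma_f(\gamma+s,\gamma+t)$ equals $\lambda(s+t)$ plus terms of
higher degree. Hence there is a unique power series $\varphi(s)=-s+\ldots$ with
$\Gamma_f(\gamma+s,\gamma+\varphi(s))=0$, and its coefficients lie in
$\Z[a_1,\ldots,a_n,\gamma,\lambda^{-1}]$.

Let $q\ge2$ be even, and put $N=n^q$, $T=n^{q/2}$ and $M=(n-1)N$. For
$0\le j<N$ with digits $j_0,\ldots,j_{q-1}$ in base $n$, let
\[
  P_j(X)=\prod_{0\le e<q}\bigl(f^e(X)\bigr)^{j_e}.
\]
This polynomial is monic of degree $j$. We look for a nonzero
\[
  \Phi(X,Y)=\sum_{j=0}^{N-1}\sum_{l=0}^{n-2}c_{jl}P_j(X)Y^l
  \qquad(c_{jl}\in K(\gamma))
\]
such that
\begin{equation}\label{vanish}
  \Phi(\gamma+s,\gamma+\varphi(s))\equiv0\pmod{s^T}.
\end{equation}
These are $T$ linear equations in $M$ unknowns, and we first estimate their
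height.

Fix a place $v$, write $|z|^+=\max(1,|z|_v)$, and let $B=B_v$ be the maximum of
the numbers $|a_i|^+$, $|\gamma|^+$ and $|\lambda^{-1}|^+$, doubled if $v$ is
archimedean. The sum of $\log B_v$ over all places, with the usual
normalization, is $O(\tau)$. For all $z$ we have
$(|z|^+)^n\le B^{O(1)}|f(z)|^+$. So there is a constant $C=C(n)$ such that, for
$0\le\delta\le1$,
\[
  |u-z|_v\le\delta|z|^+\quad\Longrightarrow\quad
  |f(u)-f(z)|_v\le B^C\delta\,|f(z)|^+.
\]
By induction, on the disc $|s|_v<B^{-Cq}$ we have
$|f^e(\gamma+s)|_v\le B|f^e(\gamma)|^+$ for $e<q$. If $C$ is large enough, the
contraction principle shows that $\varphi$ converges on this disc and is bounded
there by $1$. By Cauchy's inequality, the first $T$ Taylor coefficients of
$P_j(\gamma+s)(\gamma+\varphi(s))^l$ have absolute value at most
\[
  B^{O(qT)}\prod_{e<q}\bigl(|f^e(\gamma)|^+\bigr)^{n-1}.
\]
By \eqref{heights}, the matrix of the system \eqref{vanish} therefore has height
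\[
  h_0\le(n-1)\sum_{e<q}h(f^e(\gamma))+O(qT\tau)\le N\hh(\gamma)+O(qT\tau).
\]
Siegel's lemma in the form of Bombieri and Vaaler \cite{BV} gives a nonzero
solution $\mathbf{c}$ of projective height at most $T(h_0+\log M)/(M-T)$ plus
half the logarithm of the root discriminant of $K(\gamma)$. As $T^2=N$, we
obtain
\begin{equation}\label{siegel}
  h(\mathbf{c})\le\frac{T\hh(\gamma)}{n-1}+O(q\tau).
\end{equation}

By Lemma \ref{mono} the polynomial $\Gamma_f$ is irreducible, and its degree in
$Y$ exceeds that of $\Phi$. Their resultant with respect to $Y$ is thus a
nonzero polynomial over $K(\gamma)$ of degree $O(N)$. On the other hand
$[K(x):K]\ge n^{k-1}$. Hence $\Phi(x,y)\ne0$ once $k$ is large in terms of $q$,
and we also assume that $k\ge q$.

At a prime $\gP$ counted in $\kappa(x,y)$, Hensel's lemma gives
$y-\gamma=\varphi(x-\gamma)$. All the series involved have $\gP$-integral
coefficients, so \eqref{vanish} yields
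\[
  |\Phi(x,y)|_{\gP}\le|x-\gamma|_{\gP}^T\,\max_{j,l}|c_{jl}|_{\gP}.
\]
At all other places we estimate $\Phi(x,y)$ term by term. The product formula
then gives
\[
  T\kappa(x,y)\le h(\mathbf{c})+\log M+(n-1)\sum_{e<q}h(f^e(x))+(n-2)h(y)
  \le h(\mathbf{c})+O(q\tau),
\]
because $y$ and the $f^e(x)$ are roots of iterates of $f$. By \eqref{siegel} we
have $\kappa(x,y)\le\hh(\gamma)/(n-1)+O(qn^{-q/2}\tau)$, and it remains to
choose $q$ large in terms of $\epsilon$.
\end{proof}

\section{Proof of Theorem \ref{count}}
In this section we assume Theorem \ref{open}, and implied constants depend only
on $n$. The lower bounds come from reducible polynomials. There are
$\gg H^{n-1}$ polynomials with $a_n=0$, and the number of quadratics
$(X-u)(X-v)$ with $u,v\in\Z$ and height at most $H$ has order $H\log H$.

For the upper bounds, let $m$ be given by Theorem \ref{open} with $K=\Q$ and
$\eta=1/(2n^3)$. If $f$ is not full, then $f$ is not $m$-free, or \eqref{crit}
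fails for all critical points, or fullness fails at some level $k\le m$. By
Lemma \ref{exists}, the first case accounts for $O(H^{n-1})$ polynomials.

Consider the second case. If $z\in\C$ and $|z|>4H$, then
$|f(z)|\ge|z|^n/2>4H$, and by induction $|f^j(z)|\ge2(|z|/2)^{n^j}$. Suppose
that some critical point $\gamma\in\C$ has $|f^2(\gamma)|>4H$. As $\gamma$ has
degree less than $n$, we get
\[
  \hh(\gamma)\ge n^{-3}\log(2H)\ge\eta\,\tau(f).
\]
So in the second case $|f^2(\gamma)|\le4H$, and hence $|f(\gamma)|\le4H$, for
all critical points $\gamma$. Now the maximum of $|f(0)|$ and the numbers
$|f(\gamma)|$ is a continuous function of the roots of $f$. It is homogeneous of
degree $n$, and it vanishes only for $f=X^n$. By compactness all roots of $f$
are $O(H^{1/n})$, so that $a_i\ll H^{i/n}$. This leaves $O(H^{(n-1)/2})$ choices
for $a_1,\ldots,a_{n-1}$. These determine the critical points, and
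$f^2(\gamma)$ is then a monic polynomial of degree $n$ in $a_n$. So there are
$O(H^{1/n})$ choices for $a_n$, and the total is
$O(H^{(n-1)/2+1/n})=O(H^{n-1})$.

In the third case let $k\le m$ be the first level at which fullness fails. If
$k=1$ we use \eqref{bhargava}, or the count of reducible quadratics when $n=2$.
So let $k\ge2$. Let $U\subset\A^n$ be the complement of the hypersurface
$\Delta_1\cdots\Delta_k=0$. After discarding $O(H^{n-1})$ polynomials we have
$f\in U$, and $G=G_k(f)$ is a proper subgroup of $W_k$ that maps onto $W_{k-1}$.
We fix $G$ and, following Dietmann \cite{D}, restrict its resolvent to lines.

Let $\widetilde{U}\to U$ be the cover whose points above $f$ are the labellings
of the tree of $f$ up to level $k$. It is a Galois \'etale cover over $\Q$ with
group $W_k$, and it is geometrically connected by Lemma \ref{disc}. Each $f$
under consideration lifts to a rational point of $\widetilde{U}/G$. Call a line
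in $\A^n$ \emph{good} if it meets $\Delta_1\cdots\Delta_k=0$ in
$\deg(\Delta_1\cdots\Delta_k)$ distinct points and $\widetilde{U}$ remains
geometrically connected over it. By Lemma \ref{disc} and Bertini's theorem, the
good lines contain a dense open set of lines. So we may fix a rational direction
in which all lines outside a hypersurface are good. That hypersurface contains
$O(H^{n-1})$ of our polynomials, and the others lie on $O(H^{n-1})$ good
rational lines. Over each of these, $\widetilde{U}/G$ gives a geometrically
irreducible curve of bounded genus $g$. By Lemma \ref{mordell} it suffices to
show that $g\ge2$.

The group $G$ does not contain all transpositions of $W_k$, and it permutes the
sets of siblings transitively. Within each such set, the transpositions in $G$
therefore define an equivalence relation with at least two classes, so there are
at most $\binom{n-1}{2}$ of them. Hence $G$ contains a proportion at most
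$1-2/n$ of the conjugacy class of transpositions. Equivalently, each
transposition moves at least $2I/n$ of the $I=|W_k/G|$ cosets. A good line
contains at least $n^k$ zeros of $\Delta_k$. At each of them the discriminant of
$f^k$ has a simple zero, so inertia is generated by a transposition. The
Riemann--Hurwitz formula gives
\[
  2g-2\ge-2I+n^k\cdot\frac{I}{n}=I(n^{k-1}-2),
\]
which is positive unless $n=k=2$.

Finally let $n=k=2$, so that $f=(X-\gamma)^2+\Delta_1$ is irreducible, with
roots $\beta,\beta'$. The splitting field of $f^2$ is generated over
$\Q(\beta)=\Q(\sqrt{-\Delta_1})$ by the square roots of the conjugate numbers
$\beta-\Delta_1$ and $\beta'-\Delta_1$, whose product is $\Delta_2$. So
$G_2(f)\ne W_2$ forces $\Delta_2$ to be a square in $\Q(\beta)$, and one of
$-\Delta_1\Delta_2$ and $\Delta_2$ is a rational square. The polynomial
$-\Delta_1\Delta_2$ is squarefree of degree at least $6$, so the first
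possibility again leads to curves of genus at least $2$ over the good lines. For
the second we use
\[
  16\Delta_2=(4a_2-a_1^2+2a_1+2)^2-(8a_1+4).
\]
If this is a square, then $a_2$ is determined by $a_1$ and a divisor of the
nonzero integer $8a_1+4$. This leaves $O(H\log H)$ polynomials, and Theorem
\ref{count} follows.

\section{Proof of Theorem \ref{open}}
Suppose that the theorem fails for some $n$, $K$ and $\eta$. Then for each $m$
there is a polynomial $f=f_m$ satisfying the hypotheses, with a critical point
$\gamma$ as in \eqref{crit}, and a least $k=k_m>m$ for which the conclusion is
false. By the minimality of $k$ the polynomial $f^{k-1}$ is irreducible, and
hence so is $f^j$ for $1\le j<k$. It follows that
\begin{equation}\label{nonzero}
  f^j(0)\ne0\quad(1\le j<k),\qquad f^j(\gamma')\ne0\quad(1\le j\le k)
\end{equation}
for every critical point $\gamma'$. Indeed, $f$ is separable, and $f(\gamma')$
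has degree less than $n$ over $K$, so it is not a root of $f^{j-1}$ for
$2\le j\le k$. In particular $f^k$ is separable.

Number the critical points so that $\gamma_1=\gamma$, and put
$b=(\gamma_1,\ldots,\gamma_{n-1},a_n)$ and $L=K(b)$. The points $b$ have bounded
degree, the coefficients of $f$ are fixed polynomials in $b$, and
$\tau=\tau(f)\asymp1+h(b)$. Among the closed subsets of $\A^n$ over
$\overline{\Q}$ that contain $b$ for infinitely many $m$, choose a minimal one,
$V$. It is irreducible, and the terms lying in it form a generic sequence, to
which we restrict. Let $\FF$ be the function field of $V$, and let $F\in\FF[X]$
be the polynomial that specializes to $f$ at $b$. Then $F$ is free and all its
iterates are separable, because any failure would be inherited by every $f_m$.

From now on $m\to\infty$. Implied constants may depend on the sequence, but not
on $m$. By \eqref{crit} and \eqref{heights},
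\begin{equation}\label{large}
  h(f^j(\gamma))/\tau\to\infty\qquad\text{whenever }j=j_m\to\infty.
\end{equation}

\subsection*{Step 1: pairs of critical orbits avoid fixed curves}
Fix $i\ge2$ and a nonzero $R\in\FF[X,Y]$. Let $j=j_m\to\infty$, and put
$w=f^j(\gamma)$ and $w'=f^j(\gamma_i)$. We claim that for large $m$
\begin{equation}\label{avoid}
  R(w,w')=0\quad\Longrightarrow\quad h(w')\ll_R\tau.
\end{equation}
We may assume that $R$ is irreducible over $\FF$. If $R\in\FF[Y]$, the claim is
clear. In all other cases we show that $R(w,w')=0$ for only finitely many $m$.
For $R\in\FF[X]$ this follows from \eqref{large}.

Suppose next that no component of $R=0$ over $\overline{\FF}$ is special. By
Lemma \ref{genus} there is a $J$ such that Lemma \ref{family}(b) applies to
$R(F^J(X),F^J(Y))$. So $R(w,w')=0$ implies $h(f^{j-J}(\gamma))\ll\tau$, which by
\eqref{large} happens only finitely often.

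It remains to treat the special graphs, which are themselves defined over $\FF$.
Suppose that $f^{j+e}(\gamma)=f^{j+e'}(\gamma_i)$ for infinitely many $m$, with
fixed $e,e'\ge0$. For each such $m$, replace $j$ by the least non-negative
integer for which this equation holds. As $f$ is $m$-free, we still have
$j\to\infty$. By minimality, $(f^{j-1}(\gamma),f^{j-1}(\gamma_i))$ lies on
\[
  \Gamma_F(F^e(X),F^{e'}(Y))=0.
\]
This equation is monic in each variable, so the curve contains no horizontal or
vertical line. If it contained a graph $t\mapsto(F^c(t),F^{c'}(t))$, then
comparing degrees would give $e+c=e'+c'$, and so $F'(F^{e+c}(t))=0$
identically, which is absurd. Thus the curve has no special component, and the
previous paragraph gives a contradiction. This proves \eqref{avoid}.

\subsection*{Step 2: simple primes}
Put $z=f^k(\gamma)$. Call a prime $\p$ of $L$ \emph{simple} if $\p\nmid2n$, the
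coefficients of $f$ are $\p$-integral, $\ord_\p z=1$, and $f^j(\gamma_i)$ is a
$\p$-unit whenever $1\le j\le k$ and $(i,j)\ne(1,k)$. Let $S$ be the weight of
the simple primes. We claim that
\begin{equation}\label{simple}
  S\ge n^k\hh(\gamma)-o(n^k\tau).
\end{equation}
Fix $J\ge2$ and put $w=f^{k-J}(\gamma)$, so that $z=f^J(w)$. Lemma
\ref{family}(a) with $Q=F^J$, together with \eqref{heights}, gives
\[
  \rho(z)\ge n^k\hh(\gamma)-3n^{k-J}\hh(\gamma)-O_J(\tau).
\]
By \eqref{zeros}, the primes with $\ord_\p z=1$ have weight at least
\[
  2\rho(z)-h(z)\ge n^k\hh(\gamma)-O(n^{k-J}\tau)-O_J(\tau).
\]
We now remove those that are not simple, keeping \eqref{nonzero} in mind.

The primes that divide $2n$, or at which $f$ is not integral, have weight
$O(\tau)$. Those dividing some $f^j(\gamma_i)$ with $1\le j\le k-J$ have weight
$O(n^{k-J}\tau)$, by \eqref{zeros}. If a remaining prime divides both $z$ and
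$f^{k-s}(\gamma)$, where $1\le s<J$, then it divides $f^s(0)$. Such primes have
weight $O_J(\tau)$.

Lastly let $z'=f^{k-s}(\gamma_i)$ with $i\ge2$ and $0\le s<J$. Apply Lemma
\ref{family}(c) with $Q_1=F^J$, $Q_2=F^{J-s}$ and $w'=f^{k-J}(\gamma_i)$, and let
$R$ be the resulting polynomial. If $R(w,w')\ne0$, then
\[
  \rho(z,z')\le3h(w)+3h(w')+O_J(\tau)=O(n^{k-J}\tau)+O_J(\tau).
\]
If $R(w,w')=0$, then \eqref{avoid} gives $h(w')\ll_J\tau$, and so
$\rho(z,z')\le h(z')\ll_J\tau$. Altogether
\[
  S\ge n^k\hh(\gamma)-O(Jn^{k-J}\tau)-O_J(\tau),
\]
where the first implied constant is independent of $J$. Since $k\to\infty$ and
$J$ is arbitrary, \eqref{simple} follows.

\subsection*{Step 3: inertia}
Let $\p$ be simple. A multiple root $\xi$ of $f^k$ modulo $\p$ satisfies
$f^j(\xi)\equiv\gamma_i$ for some $i$ and some $0\le j<k$. Then $\p$ divides
$f^{k-j}(\gamma_i)$, which forces $j=0$ and $i=1$. Hence $\gamma$ is the only
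multiple root modulo $\p$, and it is a simple root of
\[
  (f^k)'(X)=n^k\prod_{j=0}^{k-1}\prod_{i=1}^{n-1}(f^j(X)-\gamma_i)
\]
modulo $\p$. So $\gamma$ is exactly a double root of $f^k$ modulo $\p$, and
$f''(\gamma)/2$ is a $\p$-unit. Since $\ord_\p f^k(\gamma)=1$, Hensel's lemma
factors $f^k$ over $L_\p$ as an Eisenstein quadratic in $X-\gamma$ times a
polynomial with separable reduction.

Let $E$ be the splitting field of $f^k$ over $L$, and let $\gP$ be a prime of $E$
above $\p$. Exactly two roots $x,y$ of $f^k$ are congruent to $\gamma$ modulo
$\gP$, and the inertia group of $\gP$ over $L$ is generated by the transposition
$(x\,y)$. Thus $(x\,y)\in G_k(f)$, and $x,y$ are siblings. Moreover
\[
  \ord_{\gP}(x-\gamma)+\ord_{\gP}(y-\gamma)=\ord_{\gP}z,\qquad
  \sum_{\gP\mid\p}\ord_{\gP}(z)\,\ell(\gP)=\ell(\p).
\]
Let $\mathcal{T}$ be the set of ordered pairs $(x,y)$ of sibling roots of $f^k$
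with $(x\,y)\in G_k(f)$. Summing over the simple primes, we obtain in the
notation of Lemma \ref{share}
\begin{equation}\label{total}
  S\le\sum_{(x,y)\in\mathcal{T}}\kappa(x,y).
\end{equation}

\subsection*{Step 4: conclusion}
There are $(n-1)n^k$ ordered pairs of siblings. By the choice of $k$, at least
one of them is missing from $\mathcal{T}$. Since $f^{k-1}$ is irreducible,
$G_k(f)$ permutes the $n^{k-1}$ sets of siblings transitively, so a pair is
missing from each of these sets. Now \eqref{simple}, \eqref{total} and Lemma
\ref{share} give
\[
  n^k\hh(\gamma)-o(n^k\tau)\le
  \bigl((n-1)n^k-n^{k-1}\bigr)\left(\frac{\hh(\gamma)}{n-1}+o(\tau)\right).
\]
Hence $\hh(\gamma)=o(\tau)$, contrary to \eqref{crit}. Theorem \ref{open} is
proved.

\begin{thebibliography}{99}
\bibitem{BR} \textsc{Baker, M. \& Rumely, R.} Equidistribution of small points,
rational dynamics, and potential theory, \textit{Ann. Inst. Fourier}
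\textbf{56} (2006), 625--688.
\bibitem{BJ} \textsc{Benedetto, R.L. \& Juul, J.} Odoni's conjecture for number
fields, \textit{Bull. London Math. Soc.} \textbf{51} (2019), 237--250.
\bibitem{BP} \textsc{Ben-Porath, O.} Enumerative Galois theory via uniform
Bombieri--Lang, arXiv:2612.46628.
\bibitem{B} \textsc{Bhargava, M.} Galois groups of random integer polynomials
and van der Waerden's Conjecture, \textit{Ann. of Math.} \textbf{201} (2025),
339--377.
\bibitem{BV} \textsc{Bombieri, E. \& Vaaler, J.} On Siegel's lemma,
\textit{Invent. Math.} \textbf{73} (1983), 11--32.
\bibitem{BT} \textsc{Bridy, A. \& Tucker, T.J.} Finite index theorems for
iterated Galois groups of cubic polynomials, \textit{Math. Ann.} \textbf{373}
(2019), 37--72.
\bibitem{CS} \textsc{Call, G.S. \& Silverman, J.H.} Canonical heights on
varieties with morphisms, \textit{Compositio Math.} \textbf{89} (1993),
163--205.
\bibitem{CHM} \textsc{Caporaso, L., Harris, J. \& Mazur, B.} Uniformity of
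rational points, \textit{J. Amer. Math. Soc.} \textbf{10} (1997), 1--35.
\bibitem{D} \textsc{Dietmann, R.} On the distribution of Galois groups,
\textit{Mathematika} \textbf{58} (2012), 35--44.
\bibitem{DK} \textsc{Dittmann, P. \& Kadets, B.} Odoni's conjecture on arboreal
Galois representations is false, \textit{Proc. Amer. Math. Soc.} \textbf{150}
(2022), 3335--3343.
\bibitem{G} \textsc{Gallagher, P.X.} The large sieve and probabilistic Galois
theory, in \textit{Analytic number theory}, Proc. Sympos. Pure Math., Amer.
Math. Soc. (1973), 91--101.
\bibitem{GNT} \textsc{Gratton, C., Nguyen, K. \& Tucker, T.J.} $ABC$ implies
primitive prime divisors in arithmetic dynamics, \textit{Bull. London Math.
Soc.} \textbf{45} (2013), 1194--1208.
\bibitem{Hi} \textsc{Hindes, W.} The Vojta conjecture implies Galois rigidity in
dynamical families, \textit{Proc. Amer. Math. Soc.} \textbf{144} (2016).
\bibitem{Hu} \textsc{Huang, K.} Generalized greatest common divisors for orbits
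under rational functions, \textit{Monatsh. Math.} \textbf{191} (2020),
103--123.
\bibitem{I} \textsc{Ingram, P.} A finiteness result for post-critically finite
polynomials, \textit{Int. Math. Res. Not.} (2012), 524--543.
\bibitem{JKMT} \textsc{Juul, J., Kurlberg, P., Madhu, K. \& Tucker, T.J.} Wreath
products and proportions of periodic points, \textit{Int. Math. Res. Not.}
(2016), 3944--3969.
\bibitem{K} \textsc{Kadets, B.} Large arboreal Galois representations,
\textit{J. Number Theory} \textbf{210} (2020), 416--430.
\bibitem{L} \textsc{Looper, N.} Dynamical Galois groups of trinomials and
Odoni's conjecture, \textit{Bull. London Math. Soc.} \textbf{51} (2019),
278--292.
\bibitem{O} \textsc{Odoni, R.W.K.} The Galois theory of iterates and composites
of polynomials, \textit{Proc. London Math. Soc.} \textbf{51} (1985), 385--414.
\bibitem{OAI} \textsc{OpenAI} Vojta's conjecture and strong Bombieri--Lang,
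OpenAI Math Release preprint, December 11, 2026.
\bibitem{P} \textsc{Pakovich, F.} Algebraic curves $A^{\circ l}(x)-U(y)=0$ and
arithmetic of orbits of rational functions, \textit{Mosc. Math. J.}
\textbf{20} (2020), 153--183.
\bibitem{Si} \textsc{Silverman, J.H.} Generalized greatest common divisors,
divisibility sequences, and Vojta's conjecture for blowups, \textit{Monatsh.
Math.} \textbf{145} (2005), 333--350.
\bibitem{Sp} \textsc{Specter, J.} Polynomials with surjective arboreal Galois
representations exist in every degree, arXiv:1803.00434.
\bibitem{St} \textsc{Stoll, M.} Galois groups over $\Q$ of some iterated
polynomials, \textit{Arch. Math.} \textbf{59} (1992), 239--244.
\bibitem{V} \textsc{Vojta, P.} A more general $abc$ conjecture, \textit{Int.
Math. Res. Not.} (1998), 1103--1116.
\bibitem{W} \textsc{van der Waerden, B.L.} Die Seltenheit der reduziblen
Gleichungen und der Gleichungen mit Affekt, \textit{Monatsh. Math. Phys.}
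\textbf{43} (1936).
\end{thebibliography}
\end{document}
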